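\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\begin{document}

\begin{center}
{\LARGE\bf Factors with a regular maximal abelian subalgebra\\[0.5ex] but no Cartan subalgebra}
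\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct factors of type $\II_\infty$ and of every type $\III_\lambda$, $0 \leq \lambda \leq 1$, that have a regular maximal abelian subalgebra in the sense of Dixmier but have no Cartan subalgebra. They come from an outer action of the free group $\F_2$ on the hyperfinite $\II_1$ factor $R$, no cocycle perturbation of which preserves a diffuse abelian subalgebra. The crossed product $R \rtimes \F_2$ has no regular maximal abelian subalgebra, which confirms a prediction of Popa, while its infinite amplification has one.
\end{abstract}

\section*{Introduction}

A maximal abelian subalgebra (MASA) of a von Neumann algebra $M$ is \emph{regular} if the unitaries that normalize it generate $M$. Dixmier \cite{Di54} isolated this property in 1954 as the main feature of the group measure space construction. Following Vershik and Feldman--Moore, a regular MASA is called a \emph{Cartan subalgebra} when it is also the range of a faithful normal conditional expectation. The expectation is what connects the notion to ergodic theory: by \cite{FM77}, a factor has a Cartan subalgebra exactly when it is the von Neumann algebra of a countable nonsingular equivalence relation, twisted by a $2$-cocycle. Here and below, all von Neumann algebras have separable predual.

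In a finite factor, the expectation always exists. In an infinite factor it may not, as the inclusion $\rL^\infty([0,1]) \subset \B(\rL^2([0,1]))$ shows. In the classical examples, however, one can recover it by changing the MASA. A type $\mathrm{I}$ factor has an atomic MASA. If a nondiscrete second countable locally compact group $G$ acts freely on $X$, then $\rL^\infty(X)$ is a regular MASA without expectation in $\rL^\infty(X) \rtimes G$, but a cross section of the action provides a Cartan subalgebra \cite{FHM78}. Every amenable factor has a Cartan subalgebra, by the classification theorems of Connes, Krieger and Haagerup \cite{Co76,Kr76,Ha87}. The two definitions therefore leave a basic question: \emph{does every factor with a regular MASA have a Cartan subalgebra?}

Factors without Cartan subalgebras have been known since the work of Voiculescu on free group factors \cite{Vo96}. Examples of type $\III$ were found in \cite{Sh00,HR11}, and deformation/rigidity theory has produced many others, see for instance \cite{OP10,PV14,KV19}. As far as we know, none of them was known to contain a regular MASA, and the question has remained open. We answer it negatively, in every type where a negative answer is possible.

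\begin{letterthm} \label{thm main}
There is a $\II_1$ factor $M$ such that, for every infinite amenable factor $N$, the factor $M \ovt N$ has a regular MASA but no Cartan subalgebra. In particular, factors with these two properties exist in type $\II_\infty$ and in type $\III_\lambda$ for every $\lambda \in [0,1]$.
\end{letterthm}

The factor $M$ is a crossed product of the hyperfinite $\II_1$ factor $R$ by an outer action. For an amenable group $\Gamma$, such a crossed product $R \rtimes \Gamma$ always has a Cartan subalgebra contained in $R$. This follows from Ocneanu's theorem \cite{Oc85}, and it was extended to amenable groupoids in \cite[Theorem B]{PSV20}. For a free group, Ozawa and Popa \cite{OP10} showed that the trivial action gives a factor with no Cartan subalgebra. There, the obstruction is the large relative commutant of $R$, and it disappears when the action is outer. In the closing remarks of \cite{Po19}, Popa predicted that one should nevertheless obtain factors without Cartan subalgebras from actions that mix the Cartan subalgebras of $R$ well enough. The next theorem provides such an action.

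\begin{letterthm} \label{thm crossed}
There is an outer action $\alpha : \F_2 \curvearrowright R$ such that $M=R \rtimes \F_2$ is a full factor with the following properties.
\begin{enumerate}[(1)]
\item $M \ovt \B(\ell^2)$ has a regular MASA.
\item For every amenable factor $N$, finite or infinite, $M \ovt N$ has no Cartan subalgebra.
\end{enumerate}
\end{letterthm}

Taking $N=\C$, we see that $M$ has no regular MASA. Thus the existence of a regular MASA, unlike that of a Cartan subalgebra, is not invariant under stable isomorphism.

The action is in fact very far from preserving a Cartan subalgebra. Let $s_1,s_2$ be the free generators of $\F_2$.

\begin{letterthm} \label{thm dynamics}
The action in Theorem \ref{thm crossed} can be chosen so that no diffuse abelian von Neumann subalgebra $C \subset R$ is unitarily conjugate to both $\alpha_{s_1}(C)$ and $\alpha_{s_2}(C)$. Equivalently, no cocycle perturbation of $\alpha$ leaves a diffuse abelian von Neumann subalgebra globally invariant.
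\end{letterthm}

We now describe the proofs. The action is an infinite tensor product of inner actions on matrix algebras $\M_{d_j}$, so it factors through the compact group $K=\prod_j \rU(d_j)$. The diagonal Cartan subalgebra $D \subset R$ is not invariant, but the \emph{distribution} of $\alpha_k(D)$ is invariant when $k \in K$ is Haar distributed. The regular MASA of Theorem \ref{thm crossed}.(1) is the direct integral of all these algebras, viewed inside $M \ovt \B(\rL^2(K))$.

For Theorem \ref{thm crossed}.(2), the dichotomy of Popa and Vaes \cite{PV14} reduces the problem to a variant of Theorem \ref{thm dynamics}. Suppose that $C$ is invariant under a cocycle perturbation. We encode $C$ by a sequence of almost invariant normal states, as in the weak compactness method of Ozawa and Popa \cite{OP10}. We then use spectral gap to pass from the countable group to the compact one, an idea familiar from Ioana's work on profinite actions \cite{Io16}. The difficulty is that nothing is known about the cocycle, so the gap has to survive all local perturbations with a constant that does not depend on them. We obtain this uniformity from a theorem of Bordenave and Collins on random unitaries \cite{BC24}, by letting the $d_j$ grow fast. It follows that $C$ is almost invariant under a whole tail subgroup $\prod_{j>n} \rU(d_j)$, and an elementary inequality rules this out.

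\tableofcontents

\section{A product action of the free group} \label{sec action}

Throughout the paper, $\Gamma=\F_2$. We write $\tr$ for the normalized trace of $\M_d=\M_d(\C)$. In a tracial von Neumann algebra $(P,\tau)$, we denote by $E_Q$ the trace preserving conditional expectation onto a subalgebra $Q$, and we put $\widetilde P=P \ovt P^{\op}$. A trace preserving automorphism $\theta$ of $P$ induces the automorphism $\widetilde\theta$ of $\widetilde P$ given by $\widetilde\theta(x \otimes y^{\op})=\theta(x) \otimes \theta(y)^{\op}$. We use the same letter for such an automorphism and for the unitary that it defines on the $\rL^2$-space.

The representation $u \mapsto \widetilde{\Ad u}$ of $\rU(d)$ on $H_d=\rL^2(\widetilde{\M}_d)$ is equivalent to $u \mapsto \overline u^{\otimes 2} \otimes u^{\otimes 2}$. Let $H_d^0$ be the orthogonal complement of its fixed vectors and let $\sigma_d$ be its restriction to $H_d^0$. For $a=(a_1,a_2) \in \rU(r)^2$ and $u=(u_1,u_2) \in \rU(d)^2$, set
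$$ T(a,u)=\sum_{i=1}^2 \bigl( a_i \otimes \sigma_d(u_i)+a_i^* \otimes \sigma_d(u_i)^* \bigr).$$
We need the following case of the main theorem of \cite{BC24}. Fix $r$ and $a \in \rU(r)^2$, and let $u^{(d)}$ be Haar distributed in $\rU(d)^2$. Then, almost surely,
\begin{equation} \label{eq BC}
\lim_{d \to \infty} \| T(a,u^{(d)}) \| = \Bigl\| \sum_{i=1}^2 \bigl( a_i \otimes \lambda(s_i)+a_i^* \otimes \lambda(s_i)^* \bigr) \Bigr\|,
\end{equation}
where $\lambda$ is the regular representation of $\Gamma$. By Fell's absorption principle and Kesten's formula, the right hand side equals $2\sqrt 3$, which is less than $7/2$.

\begin{lem} \label{lem choice}
There are integers $4 \leq d_1<d_2<\cdots$ and homomorphisms $\pi_j : \Gamma \to \rU(d_j)$ with the following properties.
\begin{enumerate}[(a)]
\item $\lim_j \tr(\pi_j(\gamma))=0$ for every $\gamma \in \Gamma \setminus \{1\}$.
\item Put $r_j=(2^{j-1}d_1 \cdots d_{j-1})^4$. Then $\| T(a,(\pi_j(s_1),\pi_j(s_2))) \| \leq 7/2$ for all $j \geq 1$ and all $a \in \rU(r_j)^2$.
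\end{enumerate}
\end{lem}
\begin{proof}
Enumerate $\Gamma \setminus \{1\}$ as $\gamma_1,\gamma_2,\dots$ and suppose that $d_1,\dots,d_{j-1}$, hence $r_j$, have been chosen. Take $\delta>0$ with $2\sqrt3+5\delta \leq 7/2$. Let $X$ be a finite $\delta$-dense subset of $\rU(r_j)^2$ for the distance $\max_i \|a_i-a_i'\|$. Let $\pi : \Gamma \to \rU(d)$ be the random homomorphism sending $(s_1,s_2)$ to $u^{(d)}$. By \eqref{eq BC} and the asymptotic freeness of Haar unitaries \cite{Vo91}, the probability that
$$ \max_{a \in X} \|T(a,u^{(d)})\| \leq 2\sqrt3+\delta \quad \text{and} \quad \max_{i \leq j} |\tr(\pi(\gamma_i))| \leq 1/j$$
tends to $1$ as $d \to \infty$. Choose $d_j$ large and let $\pi_j$ satisfy both inequalities. Since $a \mapsto T(a,u)$ is $4$-Lipschitz, (b) holds.
\end{proof}

We fix these data and put
$$ R=\overline{\bigotimes_{j \geq 1}} \, (\M_{d_j},\tr), \qquad P_n=\bigotimes_{j \leq n} \M_{d_j}, \qquad K=\prod_{j \geq 1} \rU(d_j), \qquad K_n=\prod_{j>n} \rU(d_j) \subset K.$$
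Compact groups carry their Haar probability measure. The group $K$ acts continuously on $R$ by $\alpha_k=\bigotimes_j \Ad k_j$. Let $\pi=(\pi_j)_j : \Gamma \to K$ and write $\alpha_\gamma=\alpha_{\pi(\gamma)}$. We let $M=R \rtimes_\alpha \Gamma$, with canonical unitaries $(u_\gamma)_{\gamma \in \Gamma}$.

\section{Existence of a regular maximal abelian subalgebra}

This section uses only property (a) of Lemma \ref{lem choice}. Let $D_j \subset \M_{d_j}$ be the diagonal subalgebra. Then $D=\overline{\bigotimes}_j D_j$ is a Cartan subalgebra of $R$.

\begin{lem} \label{lem random masa}
For almost every $k \in K$, the algebra $\alpha_k(D)$ is maximal abelian in $M$. In particular $R' \cap M=\C$, so the action of $\Gamma$ is outer and $M$ is a $\II_1$ factor.
\end{lem}
\begin{proof}
If $g \in \rU(d)$ and $\xi$ is uniformly distributed on the unit sphere of $\C^d$, the mean of $|\langle g\xi,\xi \rangle|^2$ is $(d|\tr(g)|^2+1)/(d+1)$. So for $\gamma \neq 1$ we have
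$$ \int_K \| E_{D_j}(k_j^{-1}\pi_j(\gamma)k_j) \|_2^2 \rd k=\frac{d_j |\tr(\pi_j(\gamma))|^2+1}{d_j+1} \longrightarrow 0.$$
By Fatou's lemma, almost every $k$ satisfies $\liminf_j \| E_{D_j}(k_j^{-1}\pi_j(\gamma)k_j) \|_2=0$ for all $\gamma \neq 1$. Fix such a $k$.

Take $x \in \alpha_k(D)' \cap M$ and $\gamma \neq 1$. Put $h=k^{-1}\pi(\gamma)k \in K$ and $y=\alpha_k^{-1}(E_R(xu_\gamma^*))$. Then
$$ y\alpha_h(c)=cy \quad \text{for all } c \in D.$$
The mean of $\|h_jch_j^*-c\|_2^2$ over $c \in \cU(D_j)$ is $2-2\|E_{D_j}(h_j)\|_2^2$. Hence, for infinitely many $j$, there is $c_j \in \cU(D_j)$ such that $z_j=\alpha_h(c_j)-c_j$ satisfies $\|z_j\|_2 \geq 1$. The elements $c_j$ and $z_j$ are uniformly bounded and lie in the $j$-th tensor factor of $R$. Approximating $y$ by elements of $\bigcup_n P_n$, we obtain, along these indices,
$$ \|yz_j\|_2=\|c_jy-yc_j\|_2 \to 0 \quad \text{and} \quad \|yz_j\|_2-\|y\|_2\|z_j\|_2 \to 0.$$
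Thus $y=0$. As this holds for all $\gamma \neq 1$, we get $x \in \alpha_k(D)' \cap R=\alpha_k(D)$. The last assertion follows because $R' \cap M \subset \alpha_k(D)' \cap M \subset R$.
\end{proof}

We identify $M \ovt \rL^\infty(K)$ with $\rL^\infty(K,M)$. The formula $\Phi(f)(k)=\alpha_k(f(k))$ defines an automorphism $\Phi$ of the subalgebra $\rL^\infty(K,R)$. The following theorem proves Theorem \ref{thm crossed}.(1).

\begin{thm} \label{thm regular}
The algebra
$$A=\Phi(\rL^\infty(K,D))=\{ F \in \rL^\infty(K,M) \mid F(k) \in \alpha_k(D) \text{ for a.e. } k \}$$
is a regular MASA of $M \ovt \B(\rL^2(K))$.
\end{thm}
\begin{proof}
Suppose that $F \in M \ovt \B(\rL^2(K))$ commutes with $A$. Since $A$ contains $1 \otimes \rL^\infty(K)$, we have $F \in \rL^\infty(K,M)$. Moreover, $F$ commutes with $\Phi(c \otimes 1)$ for all $c$ in a countable generating subset of $D$. So $F(k) \in \alpha_k(D)' \cap M$ for almost every $k$, and $F \in A$ by Lemma \ref{lem random masa}. Thus $A$ is a MASA.

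Let $\cP$ be the von Neumann algebra generated by the normalizer of $A$. If $w \in \cU(R)$ normalizes $D$, then $\Phi(w \otimes 1)$ normalizes $A$. Since $D$ is regular in $R$ and $A \subset \cP$, we get
\begin{equation} \label{eq contains}
\rL^\infty(K,R)=\Phi(\rL^\infty(K,R)) \subset \cP.
\end{equation}
For $h \in K$, define unitaries on $\rL^2(K)$ by $(\ell_h\xi)(k)=\xi(h^{-1}k)$ and $(\rho_h\xi)(k)=\xi(kh)$.

Suppose that $h_j=1$ for all but finitely many $j$. Then $\alpha_h=\Ad w$ with $w=\bigotimes_j h_j \in \cU(R)$. For $f \in \rL^\infty(K,D)$, we have
$$ \bigl( \Ad(1 \otimes \rho_h)(\Phi(f)) \bigr)(k)=\alpha_{kh}(f(kh))=\alpha_k(w)\,\alpha_k(f(kh))\,\alpha_k(w)^*.$$
Hence $\Phi(w \otimes 1)^*(1 \otimes \rho_h)$ normalizes $A$, and \eqref{eq contains} gives $1 \otimes \rho_h \in \cP$. These elements $h$ are dense in $K$, so the corresponding $\rho_h$ generate $\B(\rL^2(K))$ together with $\rL^\infty(K)$. Therefore $R \ovt \B(\rL^2(K)) \subset \cP$.

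Finally, for $\gamma \in \Gamma$ and $f \in \rL^\infty(K,D)$, we have
$$ \bigl( \Ad(u_\gamma \otimes \ell_{\pi(\gamma)})(\Phi(f)) \bigr)(k)=\alpha_k\bigl(f(\pi(\gamma)^{-1}k)\bigr).$$
So $u_\gamma \otimes \ell_{\pi(\gamma)}$ normalizes $A$. It follows that $u_\gamma \otimes 1 \in \cP$, and $\cP=M \ovt \B(\rL^2(K))$.
\end{proof}

\section{Invariant abelian subalgebras}

To treat tensor products with amenable factors, we add a second hyperfinite factor $R_0=\overline{\bigotimes}_{j \geq 1}(\M_2,\tr)$ on which the action is trivial. Put
$$ B=R \ovt R_0, \qquad B_n=P_n \otimes \M_2^{\otimes n} \quad (n \geq 0).$$
We still write $\alpha_k$ for $\alpha_k \otimes \mathrm{id}$. The algebras $B_n$ are finite dimensional and $K$-invariant, and their union is dense in $B$. For $v \in \cU(B)$, put $\widetilde v=v \otimes (v^*)^{\op} \in \cU(\widetilde B)$, so that $\widetilde{\Ad v}=\Ad \widetilde v$.

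The first lemma is the weak compactness construction of \cite[Section 3]{OP10}, in the simple form available here.

\begin{lem} \label{lem states}
Let $C \subset B$ be a von Neumann subalgebra. There are normal states $\nu_m$ on $\widetilde B$ such that:
\begin{enumerate}[(i)]
\item $\nu_m(x \otimes 1)=\nu_m(1 \otimes x^{\op})=\tau(x)$ for all $x \in B$.
\item $\lim_m \nu_m(\widetilde v)=\|E_C(v)\|_2^2$ for all $v \in \cU(B)$.
\item $\lim_m \|\nu_m \circ \widetilde\beta-\nu_m\|=0$ whenever $\beta=\Ad v \circ \alpha_k$, with $v \in \cU(B)$ and $k \in K$, satisfies $\beta(C)=C$.
\end{enumerate}
\end{lem}
\begin{proof}
The functional $x \otimes y^{\op} \mapsto \tau(xy)$ is a state on $\widetilde B_m$. Composing it with the conditional expectation onto $\widetilde B_m$ gives a normal state $\mu_m$ on $\widetilde B$ with
$$\mu_m(x \otimes y^{\op})=\tau(E_{B_m}(x)E_{B_m}(y)).$$
This state is invariant under every $\widetilde\alpha_k$. For $v \in \cU(B)$, we have $\mu_m(\widetilde v)=\|E_{B_m}(v)\|_2^2 \to 1$, hence
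$$\|\mu_m \circ \Ad \widetilde v-\mu_m\| \leq 2\bigl(2-2\mu_m(\widetilde v)\bigr)^{1/2} \to 0.$$
Put $\nu_m=\mu_m \circ E_{\widetilde C}$. Then (i) and (ii) are immediate. If $\beta(C)=C$, then $\widetilde\beta$ commutes with $E_{\widetilde C}$, which gives (iii).
\end{proof}

Let $Q_n$ be the projection of $\rL^2(\widetilde B)$ onto the vectors fixed by $\widetilde\alpha_k$ for all $k \in K_n$. The point of the next lemma is that its constant depends neither on $n$ nor on the unitaries $w_i$.

\begin{lem} \label{lem gap}
Let $n \geq 0$ and $w_1,w_2 \in \cU(B_n)$. Put $\theta_i=\Ad w_i \circ \alpha_{s_i}$. Then for all $\eta \in \rL^2(\widetilde B)$,
$$ \|\eta-Q_n\eta\|_2^2 \leq 2\sum_{i=1}^2 \|\widetilde\theta_i(\eta)-\eta\|_2^2.$$
\end{lem}
\begin{proof}
Fix $j>n$. Write $B=B_{j-1} \otimes \M_{d_j} \otimes B^{(j)}$, where $B^{(j)}$ is generated by the remaining tensor factors. Since $\dim \widetilde B_{j-1}=r_j$, this gives
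$$ \rL^2(\widetilde B)=\C^{r_j} \otimes H_{d_j} \otimes L_j, \qquad L_j=\rL^2\bigl(\widetilde{B^{(j)}}\bigr).$$
In $K_{j-1}=\rU(d_j) \times K_j$, the first factor acts only on $H_{d_j}$ and the second only on $L_j$. So the range of $Q_j-Q_{j-1}$ is $\C^{r_j} \otimes H_{d_j}^0 \otimes L_j^{K_j}$, where $L_j^{K_j}$ is the space of fixed vectors.

As $w_i \in B_{j-1}$, the automorphism $\theta_i$ is the tensor product of an automorphism of $B_{j-1}$, of $\Ad \pi_j(s_i)$, and of the action on $B^{(j)}$ of an element of $K_j$. Therefore $\widetilde\theta_i$ preserves the range of $Q_j-Q_{j-1}$ and acts on it as $a_i \otimes \sigma_{d_j}(\pi_j(s_i)) \otimes 1$ for some $a_i \in \rU(r_j)$. By Lemma \ref{lem choice}.(b), the self-adjoint operator $T=\sum_i (\widetilde\theta_i+\widetilde\theta_i^{-1})$ has norm at most $7/2$ on this range.

The range of $Q_j$ contains $\rL^2(\widetilde B_j)$, so $\sum_{j>n}(Q_j-Q_{j-1})=1-Q_n$. Thus $T$ commutes with $Q_n$ and $4-T \geq \frac12(1-Q_n)$. This proves the lemma, since $\langle (4-T)\eta,\eta \rangle=\sum_i \|\widetilde\theta_i(\eta)-\eta\|_2^2$.
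\end{proof}

Commutativity enters through the following estimate.

\begin{lem} \label{lem average}
Let $C \subset B$ be an abelian von Neumann subalgebra. For all $n \geq 0$ and $x \in B$,
$$ \int_{K_n} \|E_C(\alpha_k(x))\|_2^2 \rd k \leq \|E_{P_n \otimes R_0}(x)\|_2^2+\frac{4}{15}\|x\|_2^2.$$
\end{lem}
\begin{proof}
Fix $j>n$, put $d=d_j$ and write $B=\M_d \otimes Y$ with $Y=\M_{d_j}' \cap B$. Let $(e_{ab})$ be the matrix units of $\M_d$ and take $y \in Y$. For any state $\varphi$ on $B$, the Cauchy--Schwarz inequality applied to $e_{ab} \otimes y=(e_{aa} \otimes 1)(e_{ab} \otimes y)$ gives
$$ \sum_{a,b} |\varphi(e_{ab} \otimes y)|^2 \leq \sum_{a,b} \varphi(e_{aa} \otimes 1)\,\varphi(e_{bb} \otimes y^*y)=\varphi(1 \otimes y^*y).$$
We apply this to $\varphi=\chi \circ E_C$ for every character $\chi$ of $C$. Since $C$ is abelian, we get $\sum_{a,b}|E_C(e_{ab} \otimes y)|^2 \leq E_C(1 \otimes y^*y)$, hence
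\begin{equation} \label{eq abelian}
\sum_{a,b} \|E_C(e_{ab} \otimes y)\|_2^2 \leq \|y\|_2^2.
\end{equation}

Let $e_C$ be the projection of $\rL^2(B)$ onto $\rL^2(C)$ and put $S_j=\int_{\rU(d_j)} \alpha_u^{-1}e_C\alpha_u \rd u$. The representation of $\rU(d)$ on $V=\rL^2(\M_d) \ominus \C 1$ is irreducible and nontrivial. By Schur's lemma, $S_j$ preserves $V \otimes \rL^2(Y)$ and acts on it as $1 \otimes t$ for some positive operator $t$. Let $(f_c)$ be an orthonormal basis of $V$. The sum $\sum_c \|E_C(f_c \otimes y)\|_2^2$ does not depend on this basis, and it is at most the corresponding sum for the orthonormal basis $(\sqrt d\, e_{ab})$ of $\rL^2(\M_d)$. Using \eqref{eq abelian}, we obtain
$$ (d^2-1)\langle ty,y \rangle=\sum_c \|E_C(f_c \otimes y)\|_2^2 \leq d\|y\|_2^2.$$
So $S_j \leq d/(d^2-1) \leq 4/15$ on $V \otimes \rL^2(Y)$.

Now put $S=\int_{K_n} \alpha_k^{-1}e_C\alpha_k \rd k$. For $j \geq n$, let $q_j=\int_{K_j}\alpha_k \rd k$, which is the projection onto $\rL^2(P_j \otimes R_0)$. The operator $S$ commutes with $K_n$, hence with every $q_j$. For $j>n$, the range of $q_j-q_{j-1}$ is $K_n$-invariant and lies in the space $V \otimes \rL^2(Y)$ attached to $j$. Since $S=\int_{K_n}\alpha_k^{-1}S_j\alpha_k \rd k$, we have $S \leq 4/15$ on this range. The $q_j$ increase to $1$, so $S \leq q_n+\frac4{15}(1-q_n)$.
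\end{proof}

We recall Popa's intertwining criterion \cite[Theorem 2.1 and Corollary 2.3]{Po06b}. For von Neumann subalgebras $P,Q$ of a tracial von Neumann algebra $\cM$, one writes $P \prec_{\cM} Q$ if there are projections $p \in P$ and $q \in Q$, a normal unital $*$-homomorphism $\theta : pPp \to qQq$ and a nonzero partial isometry $v \in p\cM q$ with $xv=v\theta(x)$ for all $x \in pPp$. This fails if and only if there are unitaries $b_m \in P$ with $\|E_Q(xb_my)\|_2 \to 0$ for all $x,y \in \cM$. Moreover, $P \prec_\cM Q$ implies $Q' \cap \cM \prec_\cM P' \cap \cM$ \cite[Lemma 3.5]{Va08}.

\begin{thm} \label{thm invariant}
Let $C \subset B$ be an abelian von Neumann subalgebra that is unitarily conjugate in $B$ to both $\alpha_{s_1}(C)$ and $\alpha_{s_2}(C)$. Then there is $n$ such that
\begin{equation} \label{eq lower}
\|E_{P_n \otimes R_0}(b)\|_2^2 \geq 1/5 \quad \text{for all } b \in \cU(C).
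\end{equation}
In particular, $C$ is not maximal abelian in $B$.
\end{thm}
\begin{proof}
Choose $v_1,v_2 \in \cU(B)$ such that $\beta_i=\Ad v_i \circ \alpha_{s_i}$ satisfies $\beta_i(C)=C$. Put $\varepsilon=1/64$. Take $n$ and $w_1,w_2 \in \cU(B_n)$ with $\|v_i-w_i\|_2 \leq \varepsilon$, and let $\theta_i=\Ad w_i \circ \alpha_{s_i}$.

Let $\nu_m$ be the states of Lemma \ref{lem states} and let $\eta_m \in \rL^2(\widetilde B)$ be the square root of the density of $\nu_m$ with respect to the trace. By (iii) and the Powers--St\o rmer inequality,
$$\lim_m \|\widetilde\beta_i(\eta_m)-\eta_m\|_2=0.$$
By (i), the positive vector $\zeta=\widetilde\alpha_{s_i}(\eta_m)$ satisfies $\|(x \otimes 1)\zeta\|_2=\|(1 \otimes x^{\op})\zeta\|_2=\|x\|_2$ for all $x \in B$. The identity
$$ \widetilde v_i-\widetilde w_i=(1 \otimes (v_i^*)^{\op})((v_i-w_i) \otimes 1)+(w_i \otimes 1)(1 \otimes (v_i^*-w_i^*)^{\op})$$
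then shows that $\|(\widetilde v_i-\widetilde w_i)\zeta\|_2 \leq 2\varepsilon$. As $\zeta$ is self-adjoint, we get, for every $m$,
$$\|\widetilde\beta_i(\eta_m)-\widetilde\theta_i(\eta_m)\|_2=\|\widetilde v_i\zeta\widetilde v_i^*-\widetilde w_i\zeta\widetilde w_i^*\|_2 \leq 4\varepsilon.$$
So $\limsup_m \|\widetilde\theta_i(\eta_m)-\eta_m\|_2 \leq 4\varepsilon$, and Lemma \ref{lem gap} yields $\limsup_m \|\eta_m-Q_n\eta_m\|_2 \leq 8\varepsilon$. For every $k \in K_n$, it follows that
$$ \limsup_m \|\nu_m \circ \widetilde\alpha_k-\nu_m\| \leq 2\limsup_m \|\widetilde\alpha_k^{-1}(\eta_m)-\eta_m\|_2 \leq 32\varepsilon=\frac12.$$
Take $b \in \cU(C)$ and evaluate these functionals at $\widetilde b$. By (ii), $\nu_m(\widetilde b) \to 1$ and $\nu_m(\widetilde\alpha_k(\widetilde b)) \to \|E_C(\alpha_k(b))\|_2^2$. Therefore
$$ \|E_C(\alpha_k(b))\|_2^2 \geq \frac12 \quad \text{for all } k \in K_n.$$
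Integrating over $K_n$ and using Lemma \ref{lem average}, we find $\|E_{P_n \otimes R_0}(b)\|_2^2 \geq \frac12-\frac4{15} \geq \frac15$.

By \eqref{eq lower}, we have $C \prec_B P_n \otimes R_0$, hence $(P_n \otimes R_0)' \cap B \prec_B C' \cap B$. The algebra on the left is a $\II_1$ factor, so $C' \cap B$ is not abelian.
\end{proof}

Theorem \ref{thm dynamics} follows for the action of Section \ref{sec action}. Indeed, a diffuse abelian subalgebra of $R$ contains unitaries $b_m$ that tend weakly to $0$. Then $\|E_{P_n}(b_m)\|_2 \to 0$ for every $n$, which is incompatible with \eqref{eq lower}. The two formulations in Theorem \ref{thm dynamics} are equivalent because a $1$-cocycle of $\F_2$ can take arbitrary values at $s_1$ and $s_2$.

\section{Absence of Cartan subalgebras}

Put $\cM=M \ovt R_0=B \rtimes \Gamma$. For $x \in \cM$ and $\gamma \in \Gamma$, let $x^{(\gamma)}=E_B(xu_\gamma^*)u_\gamma$. The map $x \mapsto x^{(\gamma)}$ is a normal $B$-bimodular projection onto $Bu_\gamma$.

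We use the theorem of Popa and Vaes \cite[Theorem 1.6]{PV14}: for any trace preserving action of a free group $\Gamma$ on a tracial von Neumann algebra $B$ and any amenable von Neumann subalgebra $A \subset B \rtimes \Gamma$, either $A \prec_{B \rtimes \Gamma} B$, or the algebra generated by the normalizer of $A$ is amenable relative to $B$. The first two paragraphs of the next proof adjust the resulting intertwiner as in the proof of \cite[Theorem A.1]{Po06a}.

\begin{lem} \label{lem position}
If $\cM$ has a Cartan subalgebra, then it has one that is contained in $B$.
\end{lem}
\begin{proof}
Let $A \subset \cM$ be a Cartan subalgebra. Since $\Gamma$ is not amenable, $\cM$ is not amenable relative to $B$, so $A \prec_\cM B$. Take $p,q,\theta,v$ as in the definition of this relation. Put $Z=\theta(Ap)$ and $\cP=Z' \cap q\cM q$. We have $vv^* \in (Ap)' \cap p\cM p=Ap$ and $e_0:=v^*v \in \cP$. Thus $Ze_0=v^*Av$ is a Cartan subalgebra of $e_0\cM e_0$.

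Let $C_1$ be a MASA of $qBq$ containing $Z$. Then $C_1 \subset \cP$. In a finite von Neumann algebra, every projection is equivalent to a projection in any given MASA \cite{Ka84}. Hence $e_0$ is equivalent in $\cP$ to a projection $e$ that commutes with $C_1$. The equivalence is implemented by a partial isometry that commutes with $Z$, so $Ze$ is a Cartan subalgebra of $e\cM e$. By maximality, $Ze=C_1e$. With $\cQ=C_1' \cap q\cM q$, we therefore have
$$ e \in \cQ, \qquad e\cQ e=C_1e, \qquad \cQ \cap B=C_1.$$

We claim that $e \in B$. Suppose that $y=e^{(\gamma)}$ is nonzero for some $\gamma \neq 1$. By bimodularity $y \in \cQ$, so the partial isometry $w$ in the polar decomposition of $y$ lies in $\cQ \cap Bu_\gamma$. The projections $w^*w$ and $ww^*$ belong to $\cQ \cap B=C_1$. They are central and equivalent in $\cQ$, so they are equal to the same projection $f$. We have $fe \neq 0$ because $(fe)^{(\gamma)}=fy=y$.

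Thus $fe$ is a nonzero abelian projection of the finite algebra $\cQ$. Under its central support, choose a nonzero central projection $z \leq f$ such that $\cQ z$ is homogeneous of type $\mathrm{I}_r$ with $r<\infty$. Then $z=\sum_{i=1}^r a_ia_i^*$ for some $a_i \in \cQ$ with $a_i^*a_i=ez$. Fix $i,j$. For each $m \geq 1$, we can write $a_i^*w^ma_j=c_me$ with a contraction $c_m \in C_1$, and
$$ \|a_i^*w^ma_j\|_2^2=\tau(c_m^*E_B(c_me)) \leq \|E_B(a_i^*w^ma_j)\|_2.$$
Here $w^m$ is a contraction in $Bu_{\gamma^m}$, and $\gamma^m$ leaves every finite subset of $\Gamma$. Approximating $a_i$ and $a_j$ by bounded elements with finite Fourier series, we see that the right hand side tends to $0$. So $zw^m=\sum_{i,j}a_i(a_i^*w^ma_j)a_j^*$ tends to $0$ in $\|\cdot\|_2$. This is absurd, since $zw^m$ is a unitary of $\cQ z$. The claim is proved.

Now $C_1e \subset eBe$ is a Cartan subalgebra of $e\cM e$. It is diffuse, so after replacing $e$ by a smaller projection of $C_1e$ we may assume that $\tau(e)=1/l$ for an integer $l$. Since $B$ is a factor, it contains matrix units $(e_{ab})_{a,b \leq l}$ with $e_{11}=e$. Then $\bigoplus_a e_{a1}(C_1e)e_{1a} \subset B$ is a Cartan subalgebra of $\cM$.
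\end{proof}

\begin{lem} \label{lem conjugate}
Let $C \subset B$ be a Cartan subalgebra of $\cM$. Then $C$ and $\alpha_\gamma(C)$ are unitarily conjugate in $B$ for every $\gamma \in \Gamma$.
\end{lem}
\begin{proof}
Let $w \in \cU(\cM)$ normalize $C$. By bimodularity,
\begin{equation} \label{eq component}
w^{(\gamma)}c=(wcw^*)\,w^{(\gamma)} \quad \text{for all } c \in C \text{ and } \gamma \in \Gamma.
\end{equation}
So $p=w^*w^{(\gamma)}$ belongs to $C' \cap \cM=C$. Moreover $wp=(wp)^{(\gamma)}=w^{(\gamma)}p=wp^2$, hence $p$ is a projection. Thus $w^{(\gamma)}=wp$ is a partial isometry that normalizes $C$.

For $\gamma=1$, these partial isometries $E_B(w)$ span a weakly dense subspace of $B$. As $B$ is finite, each of them extends to a unitary of $B$ that normalizes $C$. So $C$ is a Cartan subalgebra of $B$, and so is every $\alpha_\gamma(C)$.

Given $\gamma$, regularity provides a normalizing unitary $w$ with $t=w^{(\gamma)}u_\gamma^* \neq 0$. Then $t$ is a partial isometry in $B$, and \eqref{eq component} gives $ct=t\alpha_\gamma(w^*cw)$ for all $c \in C$. Hence $C \prec_B \alpha_\gamma(C)$. By \cite[Theorem A.1]{Po06a}, two Cartan subalgebras of a $\II_1$ factor that are related in this way are unitarily conjugate.
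\end{proof}

We can now prove Theorem \ref{thm crossed}.(2).

\begin{thm} \label{thm no cartan}
For every amenable factor $N$, the factor $M \ovt N$ has no Cartan subalgebra.
\end{thm}
\begin{proof}
First take $N=R_0$. If $\cM$ had a Cartan subalgebra, Lemmas \ref{lem position} and \ref{lem conjugate} would give a MASA of $B$ that is unitarily conjugate to all its translates under $\Gamma$. This contradicts Theorem \ref{thm invariant}.

Now let $N$ be any amenable factor and suppose that $M \ovt N$ has a Cartan subalgebra. Put $N_1=N \ovt R_\infty$, where $R_\infty$ is the Araki--Woods factor of type $\III_1$. Since $R_\infty$ has a Cartan subalgebra, $M \ovt N_1$ has one too, say $A$. The factor $N_1$ is amenable and of type $\III_1$ \cite{Co73}. Its continuous core is thus an amenable $\II_\infty$ factor, hence isomorphic to $R_0 \ovt \B(\ell^2)$ \cite{Co76}. As $M$ is tracial, the core of $M \ovt N_1$ is isomorphic to $M \ovt R_0 \ovt \B(\ell^2)$.

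By \cite[Propositions 2.6 and 2.7]{HR11}, $A$ gives rise to a Cartan subalgebra $A \ovt \rL(\mathbb{R})$ of this core on which the trace is semifinite, and cutting by one of its nonzero finite projections gives a Cartan subalgebra of the corresponding corner. That corner is isomorphic to $M \ovt R_0^t \cong M \ovt R_0$ for some $t>0$. This contradicts the first case.
\end{proof}

To complete the proof of Theorem \ref{thm crossed}, it remains to check that $M$ is full. Lemma \ref{lem gap}, with $n=0$, $w_i=1$ and $\eta=x \otimes 1$, gives
$$\|x-\tau(x)\|_2^2 \leq 2\sum_{i=1}^2\|\alpha_{s_i}(x)-x\|_2^2 \quad \text{for all } x \in R.$$
Since $\F_2$ is not inner amenable, every central sequence of $M$ lies asymptotically in $R$ \cite{Ch82}. By this inequality, it is trivial.

Finally, we deduce Theorem \ref{thm main}. An infinite amenable factor $N$ is isomorphic to $\B(\rL^2(K)) \ovt N$, and it has a Cartan subalgebra $A_N$ \cite{Co76,Kr76,Ha87}. If $A$ is the MASA of Theorem \ref{thm regular}, then $A \ovt A_N$ is a regular MASA of $M \ovt \B(\rL^2(K)) \ovt N \cong M \ovt N$. This factor has no Cartan subalgebra by Theorem \ref{thm no cartan}. It is of type $\II_\infty$ when $N$ is semifinite, and of type $\III_\lambda$ when $N$ is of type $\III_\lambda$.

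\end{document}
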